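\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\pd}{\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\lambda}
\newcommand{\ls}{\lesssim}
\newcommand{\lp}{\lessapprox}

\title[Optimal stability of infinite time aggregation]{Optimal asymptotic stability of infinite time aggregation for the Patlak-Keller-Segel equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar parabolic-elliptic Patlak-Keller-Segel equation at mass $8\pi$. Up to the symmetries of the equation, every solution with a finite moment of order $p>2$ converges in $L^1$ to one fixed radial solution, at the rate $t^{1-p/2}+t^{-\kappa}\sqrt{\log t}$, where $\kappa$ is the golden ratio. No symmetry or smallness is assumed, and both exponents are optimal. The second term comes from the center of the aggregate, which approaches the center of mass like $t^{-\kappa}$. We also expand the concentration scale to all logarithmic orders.
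\end{abstract}

\maketitle

\section{Introduction}

We study the Patlak-Keller-Segel system in $\RR^2$,
\begin{equation}\label{pks}
\pd_tu=\Delta u-\nabla\cdot(u\nabla\phi_u),\qquad \phi_u=-\frac1{2\pi}\log|\cdot|\star u,\qquad u(0)=u_0\ge0 .
\end{equation}
It models cells that diffuse and move toward a chemical which they emit \cite{P,KS}. The equation is invariant under translations in space and time and under the scaling $u\mapsto\mu^{-2}u(t/\mu^2,x/\mu)$. It conserves the mass $M$ and the center of mass, and it dissipates the free energy
$$\mathcal F(u)=\int u\log u-\frac12\int u\phi_u .$$
The second moment has derivative $4M-M^2/2\pi$. When it is finite there are three regimes:
\begin{itemize}
\item if $M<8\pi$, the solution spreads self-similarly \cite{BDP};
\item if $M>8\pi$, it blows up in finite time, and stable blow-up dynamics are described in \cite{RS,CGMN};
\item if $M=8\pi$, it is global and concentrates in infinite time \cite{BCM}.
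\end{itemize}
We are concerned with the last regime. The stationary states
$$Q_{\la,\xi}(x)=\frac{8\la^2}{(\la^2+|x-\xi|^2)^2},\qquad Q_\la=Q_{\la,0},$$
have mass $8\pi$ and infinite second moment. After a translation and a scaling we may assume
\begin{equation}\label{norm}
\int u_0=8\pi,\qquad\int xu_0=0,\qquad\int|x|^2u_0=8\pi .
\end{equation}

Concentration along $Q_{\la,\xi}$ with $\la^{-2}$ of order $\log t$ was predicted in \cite{CS}. Ghoul and Masmoudi \cite{GM} proved it for data close to a truncated stationary state, with an error $O(\log\log t)$ in $\la^{-2}$. For nonradial data their theorem is conditional on a spectral gap. D\'avila, del Pino, Dolbeault, Musso and Wei \cite{DDDMW} constructed such a solution and proved its nonradial stability unconditionally. Recently Buseghin and Collot \cite{BC} showed that every solution satisfying \eqref{norm} obeys
\begin{equation}\label{bc}
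\|u(t)-Q_{\la(t),\xi(t)}\|_{L^1}=O(t^{-1+\epsilon}),\qquad \la^{-2}=(1+o(1))\log t,\qquad \xi=O(t^{-1/2+\epsilon}).
\end{equation}

These theorems compare $u$ with a stationary state whose scale depends on $u$ and is given to logarithmic accuracy at best. They yield no polynomial rate for the distance between two solutions. We find the optimal rate for this distance, the exact law of the center, and the full expansion of the scale.

Let $M_p(f)=\int|x|^pf$. Let $X_p$ be the set of $u_0\ge0$ with \eqref{norm} and $M_p(u_0)<\infty$, with the metric of $L^1((1+|x|^p)dx)$. Let $U$ be the solution with $U(0)=8e^{-|x|^2}$. Put
$$\kappa=\frac{1+\sqrt5}2,\qquad \beta=2\kappa+1=2+\sqrt5 .$$
With $\zeta$ the Riemann zeta function, define a formal series $c(a)=\sum_{j\ge1}c_ja^j$ recursively by
\begin{equation}\label{series}
a\,c(a)=\sum_{k\ge1}\zeta(k+1)\Big(\frac{a^2}{1-a+a^2c'(a)}\frac d{da}\Big)^ka .
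\end{equation}
Thus $c_1=\pi^2/6$ and $c_2=\pi^2/6+2\zeta(3)$. We write $\gamma$ for Euler's constant.

\begin{theorem}\label{main}
Let $p>2$ and $A_0>0$. There exist $C,\delta>0$ such that for every $u_0\in X_p$ with $M_p(u_0)\le A_0$ there are $t_0\in[-C,C]$, equal to $0$ if $p\le4$, and $C^1$ functions $\la,\xi$ with the following properties for $t\ge2C$.
\begin{itemize}
\item Universality and stability of the solution:
\begin{equation}\label{rate}
\|u(t)-U(t+t_0)\|_{L^1}\le C\big(t^{1-p/2}+t^{-\kappa}\sqrt{\log t}\,\big).
\end{equation}
\item Law of the scale: $\|u(t)-Q_{\la(t),\xi(t)}\|_{L^1\cap L^\infty}\le Ct^{-\delta}$, $\la(t)\to0$, and for every $n$,
\begin{equation}\label{scale}
\frac1{\la^2}=\log\frac{4t}{\la^2}-\gamma+\sum_{j=1}^nc_j\la^{2j}+O(\la^{2n+2}).
\end{equation}
\item Law of the center: if $p<2+\sqrt5$, then $\xi(t)=O(t^{(1-p)/2+\epsilon})$ for all $\epsilon>0$. If $p\ge2+\sqrt5$, then
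\begin{equation}\label{center}
\lim_{t\to\infty}t^\kappa\xi(t)=\mathbf a(u_0):=-\frac{\Gamma(\kappa)}{8\pi\,4^\kappa\,\Gamma(2\kappa)}\lim_{t\to\infty}\int|x|^{2\kappa}x\,u(t,x)\,dx,
\end{equation}
and both limits exist. If $p>3+\sqrt5$, then moreover
\begin{equation}\label{sharp}
\|u(t)-U(t+t_0)\|_{L^1}=\big(8\pi|\mathbf a(u_0)|+o(1)\big)\,t^{-\kappa}\sqrt{\log t}.
\end{equation}
\end{itemize}
\end{theorem}

Neither exponent in \eqref{rate} can be improved.

\begin{theorem}\label{opt}
\begin{itemize}
\item[(i)] Let $u_0\in X_2$ and $0<\alpha<2$. If $\|u(t)-U(t+t_0)\|_{L^1}=O(t^{-\alpha})$ for some $t_0$, then $M_q(u_0)<\infty$ for all $2\le q<2+2\alpha$.
\item[(ii)] The map $\mathbf a:X_\beta\to\RR^2$ is continuous. The set $\{\mathbf a\ne0\}$ is open and dense in $X_\beta$, so it contains smooth compactly supported data. For every $u_0\in X_\beta$ and every $t_0$,
$$\liminf_{t\to\infty}\ t^\kappa(\log t)^{-1/2}\|u(t)-U(t+t_0)\|_{L^1}\ge8\pi|\mathbf a(u_0)|.$$
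\end{itemize}
\end{theorem}

\begin{remark}
Let $0<\alpha\le\kappa$. By the two theorems, $u$ converges to a time translate of $U$ at every polynomial rate below $\alpha$ if and only if $u_0$ has all moments of order below $2+2\alpha$. In particular the hypothesis $p>2$ is necessary for any polynomial rate. We add nothing to \eqref{bc} for data with only two moments.
\end{remark}

\begin{remark}
For a general centered second moment $I$, scaling back \eqref{scale} gives
$$\frac I{8\pi\la^2}=\log t+\log\log t+\log\frac{32\pi}I-\gamma+o(1).$$
The leading constant agrees with \cite{BC}. No term of the expansion depends on the datum except through $I$.
\end{remark}

\subsection{Strategy of the proof}
Away from the aggregate, cells diffuse in the drift $-4x/|x|^2$ of a Dirac mass. This linear flow conserves the moment against $|x|^{\beta-1}x$, because $\beta^2-4\beta-1=0$. By parabolic scaling, the first moment of the outer cloud should decay like $t^{(1-\beta)/2}=t^{-\kappa}$. The aggregate must balance this first moment, which explains \eqref{center}. The linearization around a Dirac mass is familiar from finite time blow-up \cite{V,CGMN}.

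Section 2 decomposes the solution. Section 3 proves the decay of its nonradial part. The energy used there is the Hessian of $\mathcal F$, as in \cite{CD,RS,GM}, with a weight at the parabolic scale in the spirit of the matched scalar products of \cite{CGMN,BC}. Section 4 derives the law of the center by duality. In Section 5 an exact change of unknown turns the difference of two radial solutions into a solution of the planar heat equation with a nonnegative potential. The time shift removes its slowest mode. Section 6 derives \eqref{scale} from a nonlocal equation for $\la$; nonlocal modulation equations also occur in \cite{DDDMW}. Section 7 proves Theorem \ref{opt}.

\subsection{Notations and Conventions}
\begin{itemize}
\item Solutions are the unique global mild solutions \cite{W}. They are smooth and positive for $t>0$, and locally bounded in time with values in $L^\infty$ there. They depend continuously on $u_0\in L^1$. They preserve \eqref{norm}, and $\mathcal F(u(t))$ is nonincreasing for $t>0$; see \cite{BDP,BCM,BC}.
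\item We assume $2<p<6$, since Theorem \ref{main} for $p\ge6$ follows from the case $p=11/2$. Except in Section 7, $\alpha=\frac p2-1$. We put $\sigma=\min(\kappa,\frac{p-1}2)$.
\item $A\ls B$ means $A\le C(p,A_0)B$, and $A\approx B$ means $A\ls B\ls A$. We write $A\lp B$ if $A\le C(p,A_0,\epsilon)t^\epsilon B$ for every $\epsilon>0$. Unless stated otherwise, $t\ge T_0$ with $T_0=T_0(p,A_0)$ large.
\item $\delta>0$ depends only on $p$ and may decrease from line to line.
\item $r=|x|$, $\rho=r^2$, and $\|\cdot\|_q$ is the norm of $L^q(\RR^2)$. A bar denotes the angular mean, and $G_t$ is the planar heat kernel.
\end{itemize}

\section{Decomposition of the solution}

\subsection{Moments}
For $\psi$ with bounded Hessian, symmetrization gives
\begin{equation}\label{weak}
\frac d{dt}\int\psi u=\int u\Delta\psi-\frac1{4\pi}\iint\frac{(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)}{|x-y|^2}u(x)u(y).
\end{equation}

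\begin{lemma}\label{mom}
For $2\le q\le p$ and $t\ge0$ we have $M_q(u(t))\ls(1+t)^{q/2-1}$. For every $\eta>0$ and $t\ge1$ we have $\int_{r>t^{1/2+\eta}}r^pu(t)\le C_\eta$.
\end{lemma}

\begin{proof}
For convex $\psi$ the double integral in \eqref{weak} is nonnegative. Testing with $e^{(t-s)\Delta}\psi$ and approximating, we get $\int\psi u(t)\le\int u_0\,e^{t\Delta}\psi$ for all convex $\psi\ge0$. So $M_p$ stays finite. The choice $\psi=(r-\frac12t^{1/2+\eta})_+^p$ proves the second claim, because then $e^{t\Delta}\psi\le C_\eta(1+r^p)$.

If $p\ge4$, then $M_p'\le p^2M_{p-2}\ls M_p^{(p-4)/(p-2)}$, which gives the first claim for $q=p$. If $p<4$, the function $\psi=(R+\rho)^{p/2}-\frac p2R^{\alpha}\rho$ is convex and $\Delta\psi\ls R^{\alpha-1}\rho$. As $M_0$ and $M_2$ are conserved,
$$M_p(u(t))\le\int\big((R+\rho)^{p/2}-R^{p/2}\big)u(t)\ls1+R^\alpha+R^{\alpha-1}t .$$
Take $R=1+t$. The other $q$ follow by interpolation.
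\end{proof}

Let $\psi_\tau=4\tau(1-e^{-\rho/4\tau})$, $e_x=e^{-|x|^2/4\tau}$ and $\Pi=\big||x|^2-|y|^2\big|/|x-y|^2$. Define
$$k_\tau(x,y)=\frac{1-\max(e_x,e_y)}{2\pi}+\frac{|e_x-e_y|}{4\pi}(1-\Pi),\qquad B_\tau(f,g)=\iint k_\tau f(x)g(y),$$
and write $B_\tau(f)=B_\tau(f,f)$.

\begin{lemma}\label{renew}
If $u_0\in X_2$, then $\frac d{d\tau}\int\psi_\tau u(t-\tau)=B_\tau(u(t-\tau))$ for $0<\tau<t$. Hence
\begin{equation}\label{renewal}
\int\psi_tu_0=\int_0^tB_{t-s}(u(s))\,ds .
\end{equation}
The second term of $k_\tau$ does not contribute to $B_\tau(f,g)$ when $g$ is radial. With $k_\infty=\lim_{\tau\to\infty}\tau k_\tau$,
\begin{equation}\label{kb}
|k_\tau|\ls\min\Big(1,\frac{|x||y|}\tau\Big),\qquad|\tau k_\tau-k_\infty|\ls\frac{|x||y|(|x|^2+|y|^2)}\tau .
\end{equation}
\end{lemma}

\begin{proof}
We have $(\pd_\tau-\Delta)\psi_\tau=4-8e_x$, and the quotient in \eqref{weak} equals $e_x+e_y-|e_x-e_y|\Pi$. Since $\int u=8\pi$, the identity follows. The Hessian of $\psi_\tau$ is uniformly bounded, so $|k_\tau|\ls1$. The Poisson kernel $\Pi$ has angular mean $1$. For $|y|\le|x|$ we have $1-\Pi=2y\cdot(y-x)/|x-y|^2$, so $\big||x|^2-|y|^2\big||1-\Pi|\le4|x||y|$. Expanding the exponentials gives \eqref{kb}.
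\end{proof}

\subsection{Modulation}
Let $Y(x)=(2x_1,2x_2,1-\rho)/(1+\rho)$ be the inverse stereographic projection.

\begin{proposition}\label{rough}
There are $\la,\xi\in C^1([T_0,\infty))$, with $\xi=0$ for radial $u$, such that
\begin{gather}
\int u(t,x)\,Y\Big(\frac{x-\xi}\la\Big)dx=0,\label{orth}\\
\la^2\approx\frac1{\log t},\qquad|(\la^2)'|+|\xi|\ls t^{-\delta},\label{par}\\
\|u-Q_{\la,\xi}\|_{W^{1,1}\cap L^\infty}+\|(1+\rho)(u-Q_{\la,\xi})\|_2\ls t^{-\delta}.\label{close}
\end{gather}
For each fixed $k\ge0$ and $\eta>0$,
\begin{equation}\label{reg}
\|\nabla^ku\|_{L^1\cap L^\infty}\lp1,\qquad\int_{r>t^{1/2+\eta}}\rho^2u^2\lp t^{1-p}.
\end{equation}
\end{proposition}

This is a rough form of \eqref{bc} with weighted bounds and uniform constants. We prove it in the Appendix, independently of \cite{BC}. From now on we write
$$v(t,x)=u(t,x+\xi(t))=\bar v+w,\qquad b=\nabla\phi_w-\xi',\qquad m=\frac1{2\pi}\int_{|y|>r}v\,dy .$$
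Then $0\le m\le4$, $m\ls1/\rho$, and
\begin{equation}\label{veq}
\pd_tv=\Delta v+\nabla\cdot\Big((4-m)\frac x\rho\,v-vb\Big).
\end{equation}

\section{Energy estimates for the nonradial part}

\begin{proposition}\label{nonrad}
We have
\begin{gather}
\|(1+\rho)w\|_2+\Big(\int_t^{2t}\|b\|_\infty^2\Big)^{1/2}+\|rw\|_1+|\xi|\lp t^{-\sigma},\label{dec1}\\
\|w\|_{L^1\cap L^2}+\|\nabla\phi_w\|_4+|\xi'|\ls t^{-\sigma-\delta}.\label{dec2}
\end{gather}
\end{proposition}

In this section $Q=Q_{\la(t)}$ and $\omega^2=\la^2+\rho$, so that $\la^2/Q=\omega^4/8$. We set
$$g=\frac wQ-\phi_w,\qquad\D=\la^2\int Q|\nabla g|^2 .$$
The functions $w,\phi_w,g$ have zero angular mean. For such a function $f$, the integral of $f^2/\rho$ over a circle centered at $0$ is at most that of $|\nabla f|^2-|\pd_rf|^2$. We use this without comment. By \eqref{close} and the usual energy estimate with bounded drift, $\omega^2\nabla v\in L^2_{loc}(dt;L^2)$. This justifies the integrations by parts below.

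\subsection{Coercivity}

\begin{lemma}\label{coer}
We have $\int g\nabla Q=0$ and
\begin{gather}
3\int Q\phi_w^2\le\|\nabla\phi_w\|_2^2=\int w\phi_w\le\frac13\int\frac{w^2}Q,\label{gap}\\
\|\nabla\phi_w\|_2^2+\|\omega^2w/r\|_2^2+\|\omega^2\nabla w\|_2^2+\int Q\big(|g\phi_w|+\phi_w^2\big)\ls\D,\label{Dc}\\
|\xi'|+\|\nabla\phi_w\|_4\lp\|w\|_{4/3},\qquad\|b\|_\infty^2\lp\D .\label{bb}
\end{gather}
\end{lemma}

\begin{proof}
Under $x\mapsto Y(x/\la)$, the measure $Q\,dx$ is twice the area of $S^2$, and $-\Delta_{S^2}\phi_w=2w/Q$. By \eqref{orth} and $\bar w=0$, the functions $w/Q$, $\phi_w$ and $g$ are orthogonal to spherical harmonics of degree at most $1$. The next eigenvalue is $6$, which gives \eqref{gap}. Since $\pd_jQ=-2\la^{-1}QY_j(x/\la)$, we also get $\int g\nabla Q=0$.

As $\rho^2Q\le8\la^2$, we have $\int Q|g\phi_w|\le\|rQg\|_2\|\phi_w/r\|_2\le(8\D)^{1/2}\|\nabla\phi_w\|_2$. By \eqref{gap}, $\frac23\|\nabla\phi_w\|_2^2\le\int Qg\phi_w$. Together with $w=Q(g+\phi_w)$ and $|\nabla Q|\le4Q/r$, this proves \eqref{Dc}.

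Let $\psi=Y_j(x/\la)$ with $j=1,2$. Differentiating $\int v\psi=0$ and using that $\psi$ is odd, we find
$$\xi'\cdot\int v\nabla\psi=\int w\,(\pd_t\psi+\Delta\psi+\nabla\phi_{\bar v}\cdot\nabla\psi)+\int v\nabla\phi_w\cdot\nabla\psi .$$
Here $\la\int v\nabla\psi$ is close to a fixed positive multiple of the $j$-th basis vector. The bracket has $L^4$ norm $\lp1$, and $\|\nabla\phi_w\|_4\ls\|w\|_{4/3}$. This gives the first bound in \eqref{bb}. The second follows from $\|\nabla\phi_w\|_\infty\ls\|w\|_{4/3}+\|w\|_4\lp\D^{1/2}$.
\end{proof}

\subsection{The weighted energy}
For a positive radial weight $W(t,r)$ set
$$\E=\la^2\int\Big(W\frac{w^2}Q-w\phi_w\Big),\qquad\mathcal N=\la^2\int WQg^2,\qquad
\mathcal Q=\la^2\int Q\big(2\nabla g\cdot\nabla(Wg)-g^2\pd_tW\big).$$

\begin{lemma}\label{en}
There are $\eta_0,\delta>0$ such that if $0<\eta\le\eta_0$ and
\begin{equation}\label{Wh}
|W-1|+r|\pd_rW|+t|\pd_tW|\le C_W\,t^\eta\min(1,\rho/t),
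\end{equation}
then $\E'=-\mathcal Q+O(t^{-\delta}\D)$ and $\E=\mathcal N+O(t^\eta\D)$. The constants may depend on $C_W$.
\end{lemma}

\begin{proof}
The second claim follows from \eqref{Dc}. Up to a radial function, \eqref{veq} reads
$$\pd_tw=\nabla\cdot(Q\nabla g)+\xi'\cdot\nabla Q-\nabla\cdot R,\qquad R=w\nabla\phi_{\bar v-Q}+(v-Q)b .$$
Since $|\nabla\phi_{\bar v-Q}|\le\|v-Q\|_1/r$, we get $\|\omega^2R\|_2\ls t^{-\delta}\D^{1/2}$ from \eqref{close} and Lemma \ref{coer}. Let
$$\Theta=Ww/Q-\phi_w=Wg+(W-1)\phi_w=g+(W-1)w/Q.$$
It has zero angular mean, and
$$\E'=2\la^2\int\Theta\,\pd_tw+\la^2\int Q(g+\phi_w)^2\pd_tW+(\la^2)'\int\Big(\frac14W\omega^2w^2-w\phi_w\Big).$$
By \eqref{Dc}, the last term is $O(t^{\eta-\delta}\D)$, and the middle one is $\la^2\int Qg^2\pd_tW+O(t^{\eta-1}\D)$. In the first term we use the three estimates
\begin{align*}
\la^2\int Q|\nabla g||\nabla((W-1)\phi_w)|&\ls t^{\eta-1}\D^{1/2}\big(\|\nabla\phi_w\|_2+\|\phi_w/r\|_2\big)\ls t^{\eta-1}\D,\\
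\Big|\xi'\cdot\int\Theta\nabla Q\Big|\le4|\xi'|\int|W-1|\frac{|w|}r&\ls t^{\eta-1/2}|\xi'|\,\|rw\|_2\lp t^{\eta-1/2}\D,\\
\la^2\int|R||\nabla\Theta|&\ls\|\omega^2R\|_2\|\la\sqrt Q\,\nabla\Theta\|_2\ls t^{\eta-\delta}\D .
\end{align*}
What remains is $-\mathcal Q$. Take $\eta_0$ small and decrease $\delta$.
\end{proof}

The golden ratio enters through the next inequality. Let $\Delta_*=\pd_r^2+\frac{4\kappa-1}r\pd_r$ be the radial Laplacian in dimension $4\kappa$.

\begin{lemma}\label{spec}
Let $W=1/H$ satisfy \eqref{Wh} and $W\ge1$, and suppose that $|\pd_rH|\le rH/t$. Then
$$\mathcal Q\ge\la^2\int WQg^2\,\frac{\pd_tH-\Delta_*H}H-Ct^{\eta-1}\D .$$
\end{lemma}

\begin{proof}
Let $L=Q^{-1}\nabla\cdot(Q\nabla\,\cdot\,)$, $\Omega^2=4\la^2+\rho$ and $g_0=r\Omega^{2\kappa}$. Using $\kappa^2=\kappa+1$, we compute
$$\frac{Lg_0}{g_0}-\frac1\rho=\frac{8\kappa\la^2}{\omega^2\Omega^2}+\frac{4\rho}{\Omega^4}-\frac4{\omega^2}\le\frac{8(\kappa-2)\la^2}{\omega^2\Omega^2}\le0 .$$
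Put $f=g/H$. Expanding $\int QH(\pd_rf-f\pd_rg_0/g_0)^2\ge0$ gives
$$\int QH|\nabla f|^2\ge\int QH\Big(|\pd_rf|^2+\frac{f^2}\rho\Big)\ge-\int Qf^2\,\pd_rH\,\frac{\pd_rg_0}{g_0}.$$
Also $2\int Q\nabla g\cdot\nabla f=2\int QH|\nabla f|^2-\int Qf^2LH$. Hence
$$\mathcal Q\ge\la^2\int Qf^2\Big(\pd_tH-\pd_r^2H-\Big(\frac3r-\frac{4r}{\omega^2}+\frac{4\kappa r}{\Omega^2}\Big)\pd_rH\Big).$$
The inner bracket equals $(4\kappa-1)/r+O(\la^2/r^3)$. The error costs at most $Ct^{-1}\la^2\int WQg^2/\rho\ls t^{\eta-1}\D$.
\end{proof}

\subsection{Proof of Proposition \ref{nonrad}}
\emph{Proof of \eqref{dec1}.} Fix a small $\eta$. In this step the constants depend on $\eta$. Let $z=\rho/4Nt$ and $H_N=(1+z)^{-N}$. For $N=N(\eta)$ large,
$$\frac{t(\pd_t-\Delta_*)H_N}{H_N}=\frac{2\kappa+(2\kappa-1)z+Nz^2}{(1+z)^2}\ge2\kappa-\eta .$$
Take $H=t^{-\eta}+(1-t^{-\eta})H_N$. It satisfies the hypotheses of Lemma \ref{spec}, and
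$$t(\pd_t-\Delta_*)H\ge(2\kappa-\eta)H-2\kappa t^{-\eta}.$$
For $r\le r_*:=t^{1/2+\eta/4N}$ we have $H\gtrsim t^{-\eta/2}$. Therefore, for large $t$,
$$t(\pd_t-\Delta_*)H/H\ge2\kappa-2\eta-2\kappa\mathbf 1_{r>r_*}.$$
By \eqref{reg} and \eqref{Dc}, $\la^2\int_{r>r_*}WQg^2\ls t^{2\eta}(t^{1-p}+\D)$. Thus Lemma \ref{spec} gives
$$\mathcal Q\ge(2\kappa-2\eta)\mathcal N/t-Ct^{2\eta-p}-Ct^{2\eta-1}\D .$$
On the other hand $W\ge1$ and $|\pd_r\log W|^2+|\pd_t\log W|\ls1/t$, so $\mathcal Q\ge\D-C\mathcal N/t$. Take a convex combination of these two bounds, with a small weight on the second. By Lemma \ref{en}, for large $t$,
$$\E'+c_\eta\D+\frac{2\kappa-3\eta}t\,\E\le Ct^{2\eta-p}.$$
By \eqref{gap}, $\E\ge\frac1{12}\|\omega^2w\|_2^2$. Multiply by $t^{2\sigma-3\eta}$ and integrate. Since $2\sigma\le p-1$, we get $\E(t)+\int_t^{2t}\D\ls t^{3\eta-2\sigma}$. A bounded range of times is covered by \eqref{close} and by Lemma \ref{en} with $W=1$. As $\eta$ is arbitrary,
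\begin{equation}\label{ED}
\|\omega^2w\|_2^2+\int_t^{2t}\D\lp t^{-2\sigma}.
\end{equation}
Splitting at $r=t^2$ gives $\|rw\|_1\lp\|\omega^2w\|_2+t^{-2}$. Finally \eqref{norm} gives $8\pi\xi=-\int xw$. This proves \eqref{dec1}.

\emph{Proof of \eqref{dec2}.} On $[T/2,T]$ take $W=(1+\rho/\ell^2)^{-1/2}$ with $\ell^2=T^{1-\eta_0}$. It satisfies \eqref{Wh}, and $\mathcal Q\ge0$ because $r|\pd_rW|\le W$. Since $W\le\ell/r$, we have $\E\ls\ell\,\|\omega^2w\|_2\D^{1/2}$. By Lemma \ref{en} and \eqref{ED},
$$\E(T)\le\frac2T\int_{T/2}^T\E+CT^{-\delta}\int_{T/2}^T\D\ls T^{-2\sigma-\delta}.$$
Let $\mathcal I=\int Ww^2/Q$. Write $w=\sqrt Ww+(1-\sqrt W)w$ in $\int w\phi_w$, and use \eqref{gap} and $1-\sqrt W\le r/\ell$. This yields $\|\nabla\phi_w\|_2\le(\mathcal I/3)^{1/2}+\ell^{-1}\|\rho w\|_2$. Hence, at time $T$,
$$\tfrac13\la^2\mathcal I\le\E+2\la^2\ell^{-2}\|\rho w\|_2^2\ls T^{-2\sigma-\delta}.$$
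Now $\|w\|_{L^1\cap L^2}^2\ls\int(1+r)^3w^2\lp\la^2\mathcal I$, and \eqref{bb} concludes the proof. \qed

\section{Derivation of the law of $\xi(t)$}

Let $\mathbf m(f)=\int r^{2\kappa}xf$ and $c_*=\Gamma(\kappa)/(4^\kappa\Gamma(2\kappa))$.

\begin{proposition}\label{cen}
Let $p\ge\beta$. There is $\mathbf m_\infty\in\RR^2$ such that
$$|\mathbf m(u(t))-\mathbf m_\infty|\ls t^{-1/3},\qquad|\xi(t)|\ls t^{-\kappa},\qquad t^\kappa\xi(t)\to-\frac{c_*}{8\pi}\mathbf m_\infty .$$
\end{proposition}

\begin{proof}
Here $\sigma=\kappa$. Let $h(\tau,r)$ solve $\pd_\tau h=\Delta_*h$, and put $\Xi=r^{2\kappa}x\,h$. Since $\beta^2-4\beta-1=0$ and $2\beta-3=4\kappa-1$, we have $\pd_\tau\Xi=\Delta\Xi-\frac4r\pd_r\Xi$. As $\Xi$ is odd, \eqref{veq} gives
\begin{equation}\label{dual}
\frac d{dt}\int v(t)\,\Xi(T-t)=J(t):=\int\frac mr\,w\,\pd_r\Xi+\int v\,b\cdot\nabla\Xi .
\end{equation}
If $|\nabla\Xi|\ls r^{2\kappa}$, then
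$$|J|\ls j(t):=\int r^{2\kappa-3}|w|+\|b\|_\infty M_{2\kappa}(v).$$
We have $0<2\kappa-3<1$ and $M_{2\kappa}(v)\ls t^{\kappa-1}$. So \eqref{dec1} gives $\int_t^{2t}j\lp t^{1-\kappa}+t^{-1/2}$, and $\int_t^\infty j\ls t^{-1/3}$. The choice $h=1$ shows that $\mathbf m(v(t))$ converges at the rate $t^{-1/3}$. So does $\mathbf m(u(t))$, because $|\mathbf m(u)-\mathbf m(v)|\ls|\xi|t^{\kappa-1}\lp t^{-1}$.

Next take the following superposition of heat kernels of $\Delta_*$:
$$h(\tau,r)=\frac1{4^\kappa\Gamma(\kappa)}\int_0^\infty s^{\kappa-1}(\tau+s)^{-2\kappa}e^{-\rho/4(\tau+s)}\,ds .$$
It satisfies
$$h(0,r)=r^{-2\kappa},\qquad\lim_{\tau\to\infty}\tau^\kappa h(\tau,r)=c_*,\qquad h+r|\pd_rh|\ls(\tau+\rho)^{-\kappa}.$$
In particular $\Xi(0)=x$. Integrating \eqref{dual} from a fixed $t_1\ge T_0$ gives
\begin{equation}\label{xif}
-8\pi\xi(T)=\int v(t_1)\,\Xi(T-t_1)+\int_{t_1}^{T/2}J+\int_{T/2}^TJ .
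\end{equation}
By dominated convergence the first term is $(c_*\mathbf m(v(t_1))+o(1))T^{-\kappa}$. It is also $O(M_\beta(v(t_1))T^{-\kappa})$. The second term is $O(T^{-\kappa}t_1^{-1/3})$.

In the third term put $\tau=T-t$. Then $|\nabla\Xi|\ls\rho/(\tau+\rho)\le(1+\rho)/(1+\tau)$. We have
$$\|mr/(\tau+\rho)\|_4\ls\min(\tau^{-1/4},\tau^{-1}),\qquad\|(1+\rho)v\|_{L^1\cap L^{4/3}}\lp1.$$
By H\"older's inequality and \eqref{dec2}, $|J|\ls T^{-\kappa-\delta}\min(\tau^{-1/4},\tau^{-1})$. So the third term is $O(T^{-\kappa-\delta})$. Taking $t_1=T_0$ in \eqref{xif} gives $|\xi(T)|\ls T^{-\kappa}$. Letting $T\to\infty$ and then $t_1\to\infty$ gives the limit.
\end{proof}

\section{Control of the radial part}

\begin{proposition}\label{rad}
There is $t_0$ with $|t_0|\ls1$, and $t_0=0$ if $p\le4$, such that
$$\|\bar v(t)-U(t+t_0)\|_1\ls t^{-\alpha}.$$
If $\la_U$ denotes the scale of $U$, then $|\la^2(t)-\la_U^2(t+t_0)|\ls t^{-\delta}$.
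\end{proposition}

\subsection{Reduction to a heat equation with nonnegative potential}
In this section a prime denotes $\pd_\rho$, so $\Delta f=4\rho f''+4f'$ for radial $f$. Fix a shift $\tau\in\RR$. We work on $t\ge T:=T_*+2|\tau|$, where $T_*=T_*(p,A_0)$ is large. All constants are independent of $\tau$.

Let $m_1=m$, let $m_2$ be the same quantity for $U(t+\tau)$, and let $\mu=(m_1+m_2)/2$. Put $P_i=\int_\rho^\infty m_i\,d\varrho$, so that $P_1=\frac1{2\pi}\int(|y|^2-\rho)_+v\,dy$. Integrating \eqref{veq} gives
\begin{gather}
\pd_tm_1=4\rho m_1''+(8-2m_1)m_1'+\overline{w\,x\cdot b},\label{meq}\\
\pd_tP_1=\Delta P_1+(P_1')^2+S,\qquad S=\frac1\pi\int_{|y|>r}w\,y\cdot b\,dy .\label{Peq}
\end{gather}
The same equations hold for $m_2,P_2$ without the last term. At $\rho=0$ we have $P_1-P_2=4|\xi|^2$, $P_1'=P_2'=-4$, and $S(0)=\frac d{dt}4|\xi|^2$.

Let $\chi(\rho)$ be smooth, equal to $1$ near $0$ and supported in $[0,1]$. Define
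$$D=P_1-P_2-4|\xi|^2\chi,\qquad\Lambda=\exp\int_\rho^\infty\frac\mu{4\varrho}\,d\varrho,\qquad Z=\Lambda D .$$
Then $1\le\Lambda\ls1+1/\rho$ and $D(0)=D'(0)=0$. Hence $|Z|\ls1$, and $|Z|\lp\rho$ by \eqref{reg}.

\begin{lemma}\label{gauge}
We have $\pd_tZ=\Delta Z-VZ+F$ in $\RR^2$, where
\begin{equation}\label{V}
V=\frac{\mu^2}{4\rho}+\frac14\sum_{i=1}^2\int_\rho^\infty(4-m_i)|m_i'|\frac{d\varrho}\varrho,\qquad0\le V\le\frac{3\mu}\rho\ls\frac1{\rho^2},
\end{equation}
and, for some function $f\ge0$,
\begin{equation}\label{F}
|F|\le f(t)(1+\rho/t)^{-\alpha-1/2},\qquad\int_T^\infty t^{\alpha+\delta}f(t)\,dt\ls1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal L=4\rho\pd_\rho^2+(4-2\mu)\pd_\rho$. By \eqref{Peq},
$$\pd_tD=\mathcal LD+\tilde S,\qquad\tilde S=S-S(0)\chi+4|\xi|^2\mathcal L\chi .$$
From $\Lambda'/\Lambda=-\mu/4\rho$ we get
$$\Lambda\mathcal LD=\Delta Z+\Big(\mu'-\frac{\mu^2}{4\rho}\Big)Z .$$
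From \eqref{meq} we get
$$\frac{\pd_t\Lambda}\Lambda=-\mu'-\frac14\sum_i\int_\rho^\infty(4-m_i)|m_i'|\frac{d\varrho}\varrho+V_1,\qquad V_1=\frac1{8\pi}\int_{|y|>r}w\,\frac{y\cdot b}{|y|^2}\,dy .$$
The terms $\mu'$ cancel. This proves the equation, with $F=\Lambda\tilde S+V_1Z$.

Both $|S|$ and $|V_1Z|$ are $\lp\|b\|_\infty\int_{|y|>r}|y||w|$. Use \eqref{dec1} for $r\le t^{1/2+\eta}$ and Lemma \ref{mom} for larger $r$. As $\eta$ is arbitrary, the last integral is $\lp t^{-\sigma}(1+\rho/t)^{-\alpha-1/2}$. For $\rho\le1$ we also have $|S-S(0)\chi|\ls\rho\|b\|_\infty(\|w\|_2+\|rw\|_1)$. Therefore
$$|F|\lp(\|b\|_\infty+t^{-\sigma})\,t^{-\sigma}(1+\rho/t)^{-\alpha-1/2}.$$
By \eqref{dec1} we may take $\int_t^{2t}f\lp t^{1-2\sigma}$. Finally $2\sigma-1=\min(\sqrt5,2\alpha)>\alpha$.
\end{proof}

Since $V\ge0$, for $T\le t'\le t$ we have
\begin{equation}\label{comp}
|Z(t)|\le e^{(t-t')\Delta}|Z(t')|+\int_{t'}^te^{(t-s)\Delta}|F(s)|\,ds .
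\end{equation}

\subsection{Choice of the time shift}

\begin{lemma}\label{LP}
Let $4<p<6$ and $\nu=\alpha-1$. Then $\|Z(t)\|_1+t\|Z(t)\|_\infty\ls T^\alpha$ for $t\ge T$. Moreover, for $T\le t\le t_1$,
$$\|Z(t)\|_1+t\|Z(t)\|_\infty\ls e(t):=T^\alpha t^{-\nu}+\Big(\frac{t_1}t\Big)^{\nu/2}\Big|\int Z(t_1)\,dx\Big| .$$
\end{lemma}

\begin{proof}
Lemma \ref{mom} gives $|Z(T)|\ls T^\alpha(T+\rho)^{-\alpha}$. So the first claim follows from \eqref{F} and \eqref{comp}. Let $X=\sup_{[T,t_1]}\|Z\|_1/e$. Applying \eqref{comp} with $t'=t/2$ when $t\ge2T$, and $|Z|\ls1$ otherwise, we get
\begin{equation}\label{sup}
\|Z(t)\|_\infty\ls(1+X)\,e(t)/t .
\end{equation}

We claim that for $T\le s\le t_1$ and $I_s=[s,\min(2s,t_1)]$,
\begin{equation}\label{kill}
\int_{I_s}\int(1+\rho/s)V|Z|\ls\Big(1+\frac X{\log T}\Big)e(s).
\end{equation}
Take a cutoff $\chi_s=\chi_0(\log r/\log s)$, equal to $1$ for $r\le s^{1/4}$ and to $0$ for $r\ge s^{1/3}$. Then $\|\Delta\chi_s\|_1\ls1/\log s$. Testing Kato's inequality $\pd_t|Z|\le\Delta|Z|-V|Z|+|F|$ with $\chi_s$ gives
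$$\int_{I_s}\int_{r\le s^{1/4}}V|Z|\ls\Big(s^{2/3}+\frac s{\log s}\Big)\sup_{I_s}\|Z\|_\infty+s^{-\nu}.$$
By \eqref{V}, the region $r>s^{1/4}$ contributes at most $C\sup_{I_s}(s^{1/2}\|Z\|_\infty+s^{-1}\|Z\|_1)$ to \eqref{kill}. With \eqref{sup} this proves the claim.

Integrate $\frac d{dt}\int Z=\int(F-VZ)$ from $t$ to $t_1$, and sum \eqref{kill} over $s=2^jt$. This gives
$$\Big|\int Z(t)\Big|\ls(1+X/\log T)\,e(t).$$
Next, for radial $N$ and $0\le s<t$, Taylor's formula gives
$$\Big\|e^{(t-s)\Delta}N-G_t\int N\Big\|_1\ls\int\min\Big(1,\frac{s+\rho}t\Big)|N| .$$
The right side is $O(t^{-\nu})$ if $|N|\le(s+\rho)^{-\alpha}$. Insert this in Duhamel's formula from time $T$, and use \eqref{kill} for the term $VZ$. Since $\nu<1$,
$$\Big\|Z(t)-G_t\int Z(t)\Big\|_1\ls T^\alpha t^{-\nu}+\Big(1+\frac X{\log T}\Big)\sum_{s=2^jT\le t}\frac st\,e(s)\ls\Big(1+\frac X{\log T}\Big)e(t).$$
Thus $X\ls1+X/\log T$. For $T_*$ large we get $X\ls1$, and \eqref{sup} concludes.
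\end{proof}

\begin{lemma}\label{shift}
There is $t_0$ with $|t_0|\ls1$, and $t_0=0$ if $p\le4$, such that $\|Z(t)\|_\infty\ls t^{-\alpha}$ for the shift $\tau=t_0$.
\end{lemma}

\begin{proof}
Let $p\le4$ and $\tau=0$. By Minkowski's inequality, $\|P_i\|_{1/\alpha}$ is bounded by a multiple of the $p$-th moment. So $\|Z(T)\|_{1/\alpha}\ls1$. Also $\|F(s)\|_{1/\alpha}\ls s^\alpha f(s)$. In \eqref{comp} use the $L^{1/\alpha}\to L^\infty$ bound for the heat flow when $s\le t/2$, and the $L^\infty$ bound when $s\ge t/2$. The claim follows.

Let $p>4$. We use the fourth moment as a clock. Put $d_\tau(t)=M_4(v(t))-M_4(U(t+\tau))$. Then $4\int D\,dx=d_\tau+O(|\xi|^2)$. Moreover $|Z-D|\le|Z|\log\Lambda$ and $\int\log\Lambda\,dx=\frac\pi4\int\mu\,d\rho\ls1$. By the first part of Lemma \ref{LP},
\begin{equation}\label{clock}
\Big|4\int Z(t)-d_\tau(t)\Big|\ls T^\alpha/t,\qquad|d_0(t)|\ls1 .
\end{equation}
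By \eqref{Peq}, $\frac d{dt}M_4(U(t+\tau))=4\pi\int m_2^2\,d\rho$. By Proposition \ref{rough} this lies between $c/\log t$ and $C$. So for large $t$ there is a unique $\tau(t)$ with $d_{\tau(t)}(t)=0$, and $|\tau(t)|\ls\log t$.

Apply Lemma \ref{LP} with the shift $\tau(t_1)$, for which $T\ls\log t_1$. With \eqref{clock} we get $|d_{\tau(t_1)}(t)|\lp t^{-\nu}$ on $[t_1/2,t_1]$. Hence $|\tau(t)-\tau(t_1)|\lp t^{-\nu}$ there. Summing over dyadic intervals, $\tau(t)$ has a limit $t_0$, with $|t_0|\ls1$ and $|\tau(t)-t_0|\lp t^{-\nu}$.

For the shift $t_0$, \eqref{clock} now gives $|\int Z(t)|\lp t^{-\nu}$. Letting $t_1\to\infty$ in Lemma \ref{LP}, we obtain $\|Z(t)\|_\infty\ls t^{-1-\nu}=t^{-\alpha}$.
\end{proof}

\subsection{Proof of Proposition \ref{rad}}
Take $\tau=t_0$, $E=P_1-P_2$ and $z=\bar v-U(\cdot+t_0)=2E''$. We know that $|E|\ls t^{-\alpha}$. By \eqref{close},
$$P_1(0)-P_1(1)=4\la^2\log(1+\la^{-2})+O(t^{-\delta}),$$
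and likewise for $P_2$. This proves the claim on the scales. It remains to recover two derivatives of $E$ without loss.

\emph{Step 1: freezing the potential.} Fix $t$. Let $a=\la^2(t)$ and $\ell=t^\theta$, with $\theta>0$ small compared with $\delta$. On $[t-\ell,t]$, both $\bar v$ and $U(\cdot+t_0)$ are within $O(t^{-\delta})$ of $Q_{\la(t)}$ in $L^1\cap L^\infty$. So $|m_i-4a/(a+\rho)|\ls\rho t^{-\delta}$, and \eqref{V} gives
$$\|V-V_a\|_\infty\ls t^{-\delta},\qquad V_a=\frac{4a}{\rho(a+\rho)} .$$
Let $\mathcal H=-\Delta+V_a\ge0$ be the Friedrichs extension, and let $Z^\circ=e^{-\ell\mathcal H}Z(t-\ell)$. By Duhamel's formula, Lemma \ref{shift} and \eqref{F},
$$\|Z(t)-Z^\circ\|_\infty\ls t^{-\alpha-\delta}.$$

The kernel $q_s$ of $e^{-s\mathcal H}$ satisfies $0\le q_s(x,y)\le G_s(x-y)$. By the spectral theorem, $|\pd_s^2q_s|\ls s^{-3}$. Interpolating in $s$ gives the standard bound $|\pd_sq_s|\ls s^{-2}e^{-|x-y|^2/8s}$. Hence
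$$|Z^\circ|+\ell\,|\mathcal HZ^\circ|\ls t^{-\alpha}.$$

\emph{Step 2: an ordinary differential equation.} Let $D^\circ=\frac\rho{a+\rho}Z^\circ$. We have $\Lambda(t)=\frac{a+\rho}\rho(1+O(t^{-\delta}))$, because $|\mu-4a/(a+\rho)|\ls\min(\rho t^{-\delta},1/\rho)$. So $\|E(t)-D^\circ\|_\infty\ls t^{-\alpha-\delta}$. Write $(D^\circ)'=\frac\rho{(a+\rho)^2}\,y(\rho)$. A direct computation gives $y'=-\frac{a+\rho}{4\rho}\mathcal HZ^\circ$. Therefore
$$|y(\rho)-y(a)|\ls t^{-\alpha}\ell^{-1}\big(\rho+a\log_+(a/\rho)\big).$$
Integrating $(D^\circ)'$ over $(a,\ell)$, we get $|y(a)|\log\ell\ls t^{-\alpha}$. Since $a\approx1/\log t$, it follows that
$$\int_0^{2t^2}|(D^\circ)''|\,d\rho\le\int_0^{2t^2}\frac{|y|+\rho|y'|}{(a+\rho)^2}\,d\rho\ls\frac{|y(a)|}a+t^{-\alpha}\frac{\log t}\ell\ls t^{-\alpha}.$$

\emph{Step 3: mollification.} Let $\vartheta\in C_c^\infty$ be radial, with integral $1$ and vanishing moments of orders $1,\dots,k-1$. Let $\vartheta_h$ be its rescaling to a small scale $h$. By \eqref{reg}, $\|z-\vartheta_h\star z\|_1\lp h^k$. Also $\int_{\rho>t^2}|z|\ls t^{-2}$. Next,
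$$\int_{\rho<t^2}|\vartheta_h\star z|\,dx=2\pi\int_0^\infty E''\Psi\,d\rho,\qquad\Psi(\rho)=\vartheta_h\star\big(\mathbf 1_{\rho<t^2}\,\mathrm{sign}(\vartheta_h\star z)\big).$$
The function $\Psi$ is bounded and supported in $\rho\le2t^2$. Its $C^4(\RR^2)$ norm is $O(h^{-4})$, so $|\Psi'(0)|+(1+\rho)|\Psi''|\ls h^{-4}$. Write $E=D^\circ+(E-D^\circ)$, and integrate the second part by parts twice, using $E'(0)=(D^\circ)'(0)=0$. The last integral is then
$$O(t^{-\alpha}+h^{-4}t^{-\alpha-\delta}\log t).$$
Choose $h=t^{-\delta/8}$ and $k$ large. \qed

\section{Derivation of the law of $\la(t)$ and proof of Theorem \ref{main}}

\subsection{The stability estimate}
By Propositions \ref{nonrad} and \ref{rad}, $u(t)$ is within $C(t^{-\alpha}+t^{-\sigma-\delta})$ of $U(t+t_0,\cdot-\xi)$ in $L^1$. Expanding in $\xi$ with \eqref{close} and \eqref{reg}, we get
\begin{equation}\label{final}
\|u(t)-U(t+t_0)+\xi\cdot\nabla Q_\la\|_1\ls t^{-\alpha}+t^{-\sigma-\delta},\qquad\|\xi\cdot\nabla Q_\la\|_1=\frac{8\pi|\xi|}\la .
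\end{equation}
If $p<\beta$, then $|\xi|\lp t^{-\alpha-1/2}$ by \eqref{dec1}. If $p\ge\beta$, Proposition \ref{cen} applies. This proves \eqref{rate}, the bound on $\xi$, and \eqref{center}. If $p>3+\sqrt5$, then $\alpha>\kappa$, so \eqref{sharp} will follow from \eqref{final} and \eqref{scale}.

\subsection{The scale}
By Proposition \ref{rad} it suffices to prove \eqref{scale} for $U$. Let $a=\la_U^2$, extended by a constant to $[0,T_0]$. Applying \eqref{rate} with $p=4$ to the datum $U(1)$ gives $\|U(t+1)-U(t)\|_1\ls1/t$. With \eqref{par} and \eqref{close} we deduce
\begin{equation}\label{slow}
|a(t-\tau)-a(t)|\ls t^{-\delta}\qquad(0\le\tau\le t^{3/4}).
\end{equation}

We have $\int\psi_tU(0)=8\pi\cdot\frac{4t}{4t+1}$. By \eqref{close} and H\"older's inequality, $\|(1+r)(U-Q_{\la_U})\|_1\ls t^{-\delta}$. So by \eqref{kb} we may replace $U$ by $Q_{\la_U}$ in \eqref{renewal}. This gives
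$$\int_0^tB(\tau,a(t-\tau))\,d\tau=1+O(t^{-\delta}),\qquad B(\tau,a):=\frac{B_\tau(Q_{\sqrt a})}{8\pi}=\frac a\tau\int_0^\infty\frac{e^{-a\varrho/4\tau}}{(1+\varrho)^2}\,d\varrho .$$
For $\tau\ge t^{3/4}$ use $B=a/\tau+O(\tau^{-3/2})$. For $\tau\le t^{3/4}$ replace $a(t-\tau)$ by $a(t)$, using \eqref{slow} and $|\pd_aB|\ls\min(1/a,1/\tau)$. Since
$$\int_x^\infty\frac{e^{-s}}s\,ds=-\log x-\gamma+O(\sqrt x),\qquad\int_0^\infty\frac{\log\varrho}{(1+\varrho)^2}\,d\varrho=0,$$
we have $\int_0^RB(\tau,a)\,d\tau=a(\log(4R/a)-\gamma)+O(R^{-1/2})$. Altogether
\begin{equation}\label{volt}
\mathcal T[a](t):=a(t)\Big(\log\frac{4t}{a(t)}-\gamma\Big)+\int_0^{1-t^{-1/4}}\frac{a(st)-a(t)}{1-s}\,ds=1+O(t^{-\delta}).
\end{equation}

Let $c^{[n]}(a)=\sum_{j\le n}c_ja^j$. For large $t$ let $\hat a(t)\sim1/\log t$ solve
$$1/\hat a=\log(4t/\hat a)-\gamma+c^{[n]}(\hat a),$$
and extend $\hat a$ by a constant to smaller $t$. Then
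$$-t\pd_t\hat a=\frac{\hat a^2}{1-\hat a+\hat a^2(c^{[n]})'(\hat a)},\qquad(t\pd_t)^k\hat a=O(\hat a^{k+1}).$$
Expand $\hat a(st)$ in powers of $\log s$ for $s\ge t^{-1/2}$. Smaller $s$ contribute $O(t^{-\delta})$. Using $\int_0^1\frac{(-\log s)^k}{k!\,(1-s)}ds=\zeta(k+1)$ and \eqref{series}, we find
$$\mathcal T[\hat a]=1-\hat a\,c^{[n]}(\hat a)+\sum_{k=1}^n\zeta(k+1)(-t\pd_t)^k\hat a+O(\hat a^{n+2})=1+O(\hat a^{n+2}).$$

Let $d=a-\hat a$ and $L=\log t$. Both $a$ and $\hat a$ are $\approx1/L$. Subtracting the last display from \eqref{volt} gives
$$\Big(\frac34+o(1)\Big)L\,d(t)+\int_0^{1-t^{-1/4}}\frac{d(st)}{1-s}\,ds=O(L^{-n-2}).$$
Put $X(t)=\sup_{s\le t}|d(s)|\log^{n+3}(2+s)$. The integral is at most $(\frac14+o(1))X(t)L^{-n-2}$ in absolute value. Hence $|d(t)|\log^{n+3}(2+t)\le\frac12X(t)+C$ for large $t$, and $X$ is bounded. So $1/a=1/\hat a+O(L^{-n-1})$, which is \eqref{scale}. Theorem \ref{main} is proved. \qed

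\section{Proof of Theorem \ref{opt}}

\emph{Proof of (i).} Here the constants depend on $u$ and $t_0$. Let
$$d(\tau,s)=B_\tau(u(s))-B_\tau(U(s+t_0)),$$
where both solutions are extended by zero to negative times. By \eqref{renewal},
\begin{equation}\label{conv}
\int\psi_tu_0-8\pi\,\frac{4(t+t_0)}{4(t+t_0)+1}=\int_{-|t_0|}^td(t-s,s)\,ds .
\end{equation}
With $z=u(s)-U(s+t_0)$ we have $d=B_\tau(z)+2B_\tau(z,U(s+t_0))$. In the second term only the first part of $k_\tau$ contributes, and that part is at most $\min(1,|y|^2/\tau)$. Also $\|rz\|_1^2\ls\|z\|_1$. So \eqref{kb} gives
$$|d(\tau,s)|\ls(1+|s|)^{-\alpha}(1+\tau)^{-1}.$$
We have $\rho-\psi_t\approx\min(\rho,\rho^2/t)$. If $\alpha\le1$, then \eqref{conv} yields $\int_{\rho>t}\rho u_0\ls t^{-\alpha}\log t$, and the claim follows.

If $\alpha>1$, the right side of \eqref{conv} is $O(1/t)$. So $M_4(u_0)<\infty$ by Fatou's lemma, and $M_4(|z|)\ls1+|s|$ by Lemma \ref{mom}. Let $d_\infty(s)=\lim_{\tau\to\infty}\tau d(\tau,s)$. Use \eqref{kb} and $\|rz\|_1\|r^3z\|_1\le\|z\|_1M_4(|z|)$ for $B_\tau(z)$. For $B_\tau(z,U)$ the corresponding kernel error is $O(|y|^4/\tau)$. We get
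$$|\tau d(\tau,s)-d_\infty(s)|\ls(1+|s|)^{1-\alpha}/\tau.$$
Splitting at $s=t/2$, the right side of \eqref{conv} equals $t^{-1}\int d_\infty+O(t^{-\alpha}\log t)$. Hence, for some constant $c$,
$$\int\Big(\psi_t-\rho+\frac{\rho^2}{8t}\Big)u_0=\frac ct+O(t^{-\alpha}\log t).$$
The bracket is comparable to $\min(\rho^2/t,\rho^3/t^2)$. So the left side is $o(1/t)$, and $c=0$. Thus $\int_{\rho>t}\rho^2u_0\ls t^{1-\alpha}\log t$, which proves (i).

\emph{Proof of (ii).} Consider a sequence of data that is bounded in $X_\beta$ and converges in $L^1$. The solutions converge in $L^1$ at each time. For $\psi=r^{2\kappa}x$, the kernels in \eqref{weak} are $O(|x|^{\beta-2}+|y|^{\beta-2})$. So for fixed $t$, the quantity $\mathbf m(u(t))-\mathbf m(u_0)$ passes to the limit. The convergence $\mathbf m(u(t))\to\mathbf m_\infty$ in Proposition \ref{cen} is uniform. Therefore
$$u_0\mapsto\mathbf a(u_0)+\frac{c_*}{8\pi}\mathbf m(u_0)$$
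is continuous for the $L^1$ topology on bounded subsets of $X_\beta$. In particular $\mathbf a$ is continuous on $X_\beta$.

Suppose that $\mathbf a(u_0)=0$. Let $\eta>0$, let $e$ be a unit vector, and let $\chi\in C_c^\infty$ be a probability density. Bring $u_0+\eta R^{-\beta}\chi(\cdot-Re)$ back to \eqref{norm} by a multiplication, a translation and a scaling, and call the result $u_0^R$. Since $\beta>2$, these three maps tend to the identity as $R\to\infty$. So $u_0^R\to u_0$ in $L^1$, the distance from $u_0^R$ to $u_0$ in $X_\beta$ tends to $\eta$, and $\mathbf m(u_0^R)\to\mathbf m(u_0)+\eta e$. Hence $\mathbf a(u_0^R)\to-c_*\eta e/8\pi\ne0$. This proves density.

Finally, by \eqref{dec2}, \eqref{close} and \eqref{reg}, the odd part of $u(t)$ equals $-\xi\cdot\nabla Q_\la+o(t^{-\kappa})$ in $L^1$. As $U$ is even, the lower bound follows from \eqref{scale} and \eqref{center}. \qed

\section{Appendix}

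We prove Proposition \ref{rough}. We use two stability theorems, with absolute constants $C,c>0$.
\begin{itemize}
\item Carlen and Figalli \cite[Theorem 1.2]{CF}, in homogeneous form. Let $0\le f\in H^1(\RR^2)$ be nonzero. Then $\|\nabla f\|_2\|f\|_4^2\ge\sqrt\pi\|f\|_6^3$, and equality is attained by the multiples of $Q_{\mu,y}^{1/4}$. If $\|\nabla f\|_2\|f\|_4^2\le(1+d)\sqrt\pi\|f\|_6^3$ with $d$ small, then one such multiple $f_*$ satisfies $\|f_*\|_6=\|f\|_6$ and $\|f^6-f_*^6\|_1\le Cd^{1/2}\|f\|_6^6$.
\item Carlen \cite{Ca}. If $f\ge0$ has mass $8\pi$, finite entropy and finite logarithmic moment, then $\mathcal F(f)-\mathcal F(Q_1)\ge c\inf_{\mu,y}\|f-Q_{\mu,y}\|_1^2$.
\end{itemize}
Step 1 uses the dissipation identity of \cite{BCC} and follows the scheme of \cite{CF}.

\emph{Step 1: convergence to the stationary family.} Splitting at $r=\sqrt t$ and using Lemma \ref{mom} gives $\int\sqrt u\ls\sqrt{\log t}$. Integrating
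$$\pd_t\sqrt u=\Delta\sqrt u-\nabla\cdot(\sqrt u\,\nabla\phi_u)+4|\nabla u^{1/4}|^2-\tfrac12u^{3/2},$$
we find $s\in[t/2,t]$ such that $f=u(s)^{1/4}$ satisfies $8\|\nabla f\|_2^2-\|f\|_6^6\le t^{-1/2}$. By \eqref{norm}, $\|f\|_6\gtrsim1$. So the first theorem applies with $d=t^{-1/2}\|f\|_6^{-6}$. It gives $f_*=c_0Q_{\mu,y}^{1/4}$ with $\|f-f_*\|_6\ls d^{1/12}\|f_*\|_6$.

Rescale and translate $u(s)$ into $\tilde u$ so that $Q_{\mu,y}$ becomes $Q_1$, and rescale $f,f_*$ accordingly. Pairing $f$ with $\Delta f_*$ and with $f_*^3$, which lie in $L^{6/5}$, gives
$$\|\nabla f\|_2\ge(1-Cd^{1/12})\|\nabla f_*\|_2,\qquad\|f\|_4\ge(1-Cd^{1/12})\|f_*\|_4 .$$
But $\|\nabla f\|_2\|f\|_4^2\le(1+d)\|\nabla f_*\|_2\|f_*\|_4^2$. Since $\|f\|_4^4=8\pi$, we get $c_0=1+O(d^{1/12})$. Consequently $d\approx\mu t^{-1/2}$, $\mu\ls1$, and
$$\|\tilde u-Q_1\|_1=2\|(Q_1-\tilde u)_+\|_1\ls\|\tilde u-Q_1\|_{3/2}^{1/2}\ls d^{1/24}.$$
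By \eqref{norm} this forces $|y|\ls1$, so $M_2(\tilde u)\ls\mu^{-2}$. Also $\|\tilde u\|_{3/2}\ls1$. The Coulomb energy of $\tilde u-Q_1$ is nonnegative, so by Cauchy-Schwarz
\begin{align*}
\mathcal F(\tilde u)-\mathcal F(Q_1)&\le\int\tilde u\log\frac{\tilde u}{Q_1}\le\int(\tilde u-Q_1)_+\Big(1+\log_+\frac{\tilde u}{Q_1}\Big)\\
&\ls d^{1/48}\log(2+1/\mu)\ls t^{-\delta}.
\end{align*}
The free energy is scale invariant and nonincreasing. The second theorem now gives $\inf_{\mu,y}\|u(t)-Q_{\mu,y}\|_1\ls t^{-\delta}$ for all $t\ge T_0$.

\emph{Step 2: modulation.} At $u=Q_1$ and $(\la,\xi)=(1,0)$, the left side of \eqref{orth} vanishes. Its Jacobian in $(\xi,\la)$ is diagonal and invertible. After rescaling, the implicit function theorem gives locally unique parameters with \eqref{orth} and $\|u-Q_{\la,\xi}\|_1\ls t^{-\delta}$. By uniqueness they are $C^1$ in $t$, and $\xi=0$ for radial $u$. Differentiate \eqref{orth} using \eqref{weak}, whose right side vanishes at $Q_{\la,\xi}$. This gives $|\la\la'|\ls t^{-\delta}$.

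By \eqref{norm}, $\la+|\xi|\ls1$. Interpolating with the moment of order $3/2$ gives $\|r(u-Q_{\la,\xi})\|_1\ls t^{-\delta}$. Hence $|\xi|\ls t^{-\delta}$ and $M_1(u)\ls\la+t^{-\delta}$.

\emph{Step 3: size of the scale.} Keep the present $\delta$ fixed. Let $\ell=t^{\delta/2}$ and $K(\tau)=\int\psi_\tau u(t-\tau)\le8\pi$. For $s\in[t/2,t]$,
\begin{equation}\label{loc}
\int\psi_\ell\,u(s)=\int\psi_\ell\,Q_{\la(s)}+O(1/\ell),\qquad\int\psi_\ell\,Q_\la\approx\la^2\log(\ell/\la^2).
\end{equation}
As $\psi_\tau$ increases with $\tau$, we get $\la^2(t-\tau)\log t\ls K(\tau)+1/\ell$ for $\ell\le\tau\le t/2$. In particular $\la^2\ls1/\log t$. By Lemma \ref{renew},
$$|K'(\tau)|\ls\frac{M_1(u(t-\tau))^2}\tau\ls\frac{K(\tau)+1/\ell}{\tau\log t}\qquad(\ell\le\tau\le t/2).$$
Gronwall's inequality gives $K(t/2)\ls K(\ell)+1/\ell$. On the other hand $K(t)=8\pi+o(1)$, and $|K(t)-K(t/2)|\ls t^{-1}\int_0^{t/2}M_1(u)^2=o(1)$. Both limits are uniform in $u_0$. So $K(\ell)\gtrsim1$, and \eqref{loc} gives $\la^2(t-\ell)\gtrsim1/\log t$. This proves \eqref{par}.

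\emph{Step 4: regularity.} On $[t-1,t]$ we have $u\le L+(u-Q_{\la,\xi})_+$ with $L=C\log t$. The last function has small mass, at most $\epsilon_0$. Let $s\in[t-1,t]$ maximize $(s-t+1)\|u(s)\|_\infty$, and put $A=\|u(s)\|_\infty\ge\|u(t)\|_\infty$. If the maximum is at most $2$, then $\|u(t)\|_\infty\le2$. Otherwise $\|u\|_\infty\le2A$ on $[s-1/A,s]$. Duhamel's formula on this interval and $\|\nabla\phi_f\|_\infty^2\ls\|f\|_1\|f\|_\infty$ give
$$A\le L+C\epsilon_0A+C\sqrt A\,\big(\sqrt L+\sqrt{\epsilon_0A}\big).$$
Hence $\|u(t)\|_\infty\ls\log t$. Parabolic smoothing at the scale $(\log t)^{-1/2}$ gives the first bound in \eqref{reg}. Interpolation gives the $W^{1,1}\cap L^\infty$ bound in \eqref{close}.

Let $r\ge1$. Splitting $u$ at $|y|=r/2$ gives $|\nabla\phi_u(x)|\ls\sqrt{\log t}/r$. Apply the local $L^1$ to $L^\infty$ estimate for linear parabolic equations on a cylinder of radius $\frac12\min(r/\sqrt{\log t},\sqrt t)$. It yields
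$$u(t,x)\lp\Big(\frac1\rho+\frac1t\Big)\sup_{t/2\le s\le t}\int_{|y|>r/2}u(s)\,dy .$$
Thus $\rho u\lp1/\rho+1/t$, and $\int_{r>R}\rho^2u^2\lp R^{-2}+t^{-1}$. Taking for $R$ a small power of $t$ completes \eqref{close}. For $r>t^{1/2+\eta}$, Lemma \ref{mom} gives $u\lp t^{-1}r^{-p}$. Therefore
$$\int_{r>t^{1/2+\eta}}\rho^2u^2\lp t^{-1}\,t^{2-p}\int_{r>t^{1/2+\eta}}r^pu\lp t^{1-p},$$
which completes \eqref{reg}. \qed

\end{document}
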